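\documentclass[11pt,a4paper]{amsart}
\usepackage{a4wide,mathtools,amssymb,enumitem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{assumption}[lemma]{Assumption}
\newtheorem{example}[lemma]{Example}

\begin{document}
\title[Unbiased estimators for parabolic SPDEs]{Pointwise sampling of noise and unbiased Monte Carlo estimators for parabolic SPDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
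Expected values for stochastic partial differential equations (SPDEs) with multiplicative noise are expensive to compute. For the heat equation with space-time white noise, the known convergence rates give multilevel Monte Carlo a cost of about $\varepsilon^{-4}$ for a root mean square error $\varepsilon$. We construct an unbiased estimator with finite variance and finite expected cost, which lowers this to $\cO(\varepsilon^{-2})$. The coefficients and the test function must be smooth and the Green's function computable, as it is on a box. The noise may be white in dimension one, or have any bounded continuous covariance kernel in any dimension. It is sampled at the nodes of a random mesh and multiplied by complex amplitudes whose higher moments vanish. The construction also yields schemes of arbitrarily high weak order, and it covers stochastic Volterra equations with arbitrarily small Hurst index.
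\end{abstract}

\maketitle

\section{Introduction}

Monte Carlo estimation is simplest when unbiased samples come at a fixed price. We obtain such samples for stochastic partial differential equations (SPDEs) by evaluating the driving noise at finitely many random points. The model problem is
\begin{equation}\label{eq:spde}
\frac{\partial X}{\partial t}(t,x)=\Delta X(t,x)+f(X(t,x))+g(X(t,x))\dot W(t,x),\quad (t,x)\in(0,T]\times\cD,
\end{equation}
on a box $\cD\subset\R^d$ with Dirichlet or Neumann boundary conditions. The Gaussian noise is white in time, with spatial covariance $q(x,y)+\lambda^2\delta(x-y)$. Here $q$ is a bounded kernel, and $\lambda>0$ is allowed if $d=1$. The task is to compute
\begin{equation}\label{eq:Q}
Q:=\E\big[\Phi(X(T,x_1),\dots,X(T,x_m))\big]
\end{equation}
with root mean square error $\varepsilon$. If $X$ could be sampled exactly, the cost would be $\cO(\varepsilon^{-2})$. We ask whether this canonical cost can be reached without exact samples.

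The usual approach is multilevel Monte Carlo \cite{G15,BLS13}. It gives the cost $\cO(\varepsilon^{-2})$ when the variance of the corrections decays faster than their cost grows. For \eqref{eq:spde} this fails. With space-time white noise and mesh size $h$, a path costs $h^{-3}$ and has strong error $h^{1/2}$ \cite{Gy99}. The weak rates in \cite{D11,BD18,CJK19} are essentially twice the strong ones, which leads to the cost $\varepsilon^{-4}$. Davie and Gaines \cite{DG01} showed that for $g(u)=u$ the strong rate cannot be improved, even if other linear functionals of the noise are sampled. For bounded kernels, the finite element rates of \cite{LP} lead to the cost $\varepsilon^{-2-d/4}$ at best, even if the weak rate is twice the strong one.

Later work improves the coupling between levels by exponential integrators \cite{CHJZ22}, Milstein and antithetic schemes \cite{HS23,PV26} and multi-index differences \cite{HHP25}. These gains rest on additive noise, or on further structure or spatial regularity of the noise. The spatial order barrier for white noise was recently overcome in \cite{AGK26}, again in the additive case. As far as we know, the cost $\cO(\varepsilon^{-2})$ has remained open for nonlinear $g$, both for white noise and for rough kernels.

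In this paper we construct a random variable $\hat Q$ with
\begin{equation}\label{eq:goal}
\E[\hat Q]=Q,\qquad \E[\hat Q^2]<\infty,\qquad \E[\mathrm{cost}(\hat Q)]<\infty.
\end{equation}
An average of $\cO(\varepsilon^{-2})$ copies then answers the question. As in the work of Lord and Petersson \cite{LP}, the correlated part of the noise enters our scheme only through its values at finitely many nodes. These values are drawn directly from $q$, so no integral of $q$ is needed, and they can be handed from one mesh to another. In their scheme, stability requires only that $q$ be bounded and that the weights of the nodal values have bounded sums \cite[Lemma~4.2]{LP}. We use random nodes, weighted by the Green's function rather than by hat functions. Lemma~\ref{lem:stab} is our stability bound.

The following heuristic explains why random nodes help. Let $\zeta$ be a complex random variable with $\E[\zeta^2]=1$ whose other moments vanish. For a diffusion with generator $L$, the step $x\mapsto x+n^{-1/2}g(x)\zeta+n^{-1}f(x)\zeta^2$ acts on polynomials exactly as $I+L/n$. A Poisson number of such steps, with mean $nT$, formally gives $e^{TL}$ for every $n$. We choose $\zeta$ so that it is rarely non-real, and reach complex arguments by extrapolation from real ones. Two consecutive levels are compared one node at a time. Each exchange annihilates polynomials of a high degree, so the correction is small in $L^2(\Omega)$. No accurate strong approximation is formed, and the barrier of \cite{DG01} does not apply.

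The closest methods concern finite-dimensional diffusions. Random time grids give unbiased estimators in \cite{BK15,AK17,HTT17} and arbitrary weak order in \cite{AB21}, and non-exponential time steps are used in \cite{AK17}. The heuristic above is a complex version of uniformization \cite{J53}. Random walks with complex steps appear in \cite{BM15}. The exchange of one variable at a time is Lindeberg's, and the final randomization of the level is from \cite{M11,RG15}. Our result is one of complexity theory: it needs many derivatives, its constants are large, and we report no simulations.

We prove \eqref{eq:goal} in Section~\ref{sec:scheme} and apply it in Section~\ref{sec:examples}. Sections~\ref{sec:background} and~\ref{sec:spde} collect the tools and the assumptions.

\section{Notation and mathematical background}\label{sec:background}

An integer $M\ge2$ is fixed throughout. Constants $C$ may depend on $M$ and on the data of the problem, but not on the level, the mesh or $\varepsilon$. The notation $a\lesssim b$ means $a\le Cb$. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $\ii$ for the imaginary unit and $\sqrt{\cdot}$ for the principal square root.

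\subsection{Martingales}

For martingale differences $d_k$ and $p\ge2$, the inequalities of Burkholder and Minkowski give
\begin{equation}\label{eq:burk}
\Big\|\sum_k d_k\Big\|_p^2\le C_p\sum_k\|d_k\|_p^2 .
\end{equation}
We also use the martingale central limit theorem \cite[Theorem~7.1.4]{EK86}. Let $N^\ell$ be square integrable c\`adl\`ag martingales on $[0,T]$, starting at $0$, with continuous predictable variations. Suppose that $\E[\sup_t|N^\ell_t-N^\ell_{t-}|^2]\to0$ and that $\langle N^\ell\rangle_t\to c(t)$ in probability for each $t$, with $c$ continuous and deterministic. Then $N^\ell_T$ converges in law to a centered Gaussian variable with variance $c(T)$.

\subsection{Marked point processes}\label{sec:pp}

We need Poisson processes on $\cD$ with a deterministic intensity $\rho$, and non-explosive counting processes on an interval with a predictable intensity $\rho$. The facts below can be found in \cite{LaP17} and \cite{B81,J75}, respectively.

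Each point $z_k$ carries a mark $\eta_k$, and $\E_z$ denotes integration over the mark of a point at $z$. In the Poisson case the marks are independent. For a counting process their law may depend predictably on the past. For $\varphi\ge0$, deterministic or predictable according to the case,
\begin{equation}\label{eq:comp}
\E\sum_k\varphi(z_k,\eta_k)=\E\int\E_z[\varphi]\,\rho(z)\dd z .
\end{equation}
Moreover, $\exp(\sum_k\varphi(z_k,\eta_k)-\int\E_z[e^\varphi-1]\rho\dd z)$ has expectation at most $1$. Suppose that $\varphi\le\delta$ and $\int\E_z[\varphi]\rho\dd z\le\mu$ for constants $\delta,\mu$. Applying the last fact to $\varphi/\delta$ and using $e^x-1\le2x$ on $[0,1]$, we get
\begin{equation}\label{eq:conc}
\IP\Big(\sum_k\varphi(z_k,\eta_k)>2\mu+1\Big)\le e^{-1/\delta}.
\end{equation}
In the Poisson case, the $j$th cumulant of $\sum_k\varphi(z_k,\eta_k)$ is $\int\E_z[\varphi^j]\rho\dd z$, also for signed $\varphi$.

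If $\rho'\le\rho$ and a point at $z$ is kept with probability $\rho'(z)/\rho(z)$, then the kept points form a process of the same kind with intensity $\rho'$. If the intensity of a counting process is a given function of its own past, then this function determines its law.

\subsection{Complex multipliers and extrapolation}

\begin{lemma}\label{lem:eta}
For $r\ge4$ there is a complex random variable $\eta$ with at most $2M+2$ values such that $\IP(\eta\ne1)=8r^{-2}$, $|\eta|=r$ on $\{\eta\neq1\}$, and
\[
\E[\eta]=1,\qquad \E[\eta^j]=0\ \text{ for } 2\le j\le M,\qquad \E[|\eta|^{3/2}]\le5 .
\]
\end{lemma}

\begin{proof}
Put $\chi:=8r^{-2}$ and $\phi_k:=2\pi k/(2M+1)$ for $0\le k\le2M$. Let $\IP(\eta=1):=1-\chi$ and
\[
\IP(\eta=re^{\ii\phi_k}):=\frac1{2M+1}\Big(\chi+\frac{2\chi}{r}\cos\phi_k-2(1-\chi)\sum_{j=2}^Mr^{-j}\cos(j\phi_k)\Big).
\]
The bracket is at least $\chi/2-\frac83r^{-2}>0$. By orthogonality of the roots of unity, these probabilities sum to $\chi$. For the same reason, the atoms on the circle contribute $\chi$ to $\E[\eta]$ and $-(1-\chi)$ to $\E[\eta^j]$ for $2\le j\le M$. Finally, $\E[|\eta|^{3/2}]\le1+8r^{-1/2}\le5$.
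\end{proof}

For $\psi\colon[0,1]\to\R$, take the Lagrange interpolant at the nodes $0,1/M,\dots,1$, and let $\cJ\psi$ be the real part of its value at $\ii$. Thus $\cJ\psi$ is a fixed linear combination of $M+1$ values of $\psi$, with coefficients that sum to $1$. For $z\in\C$ and $\xi\in[0,1]$ we set $z[\xi]:=\operatorname{Re}z+\xi\operatorname{Im}z$, componentwise for vectors. Then $|z[\xi]|\le\sqrt2|z|$. If $P$ is a real polynomial in two variables of total degree at most $M$, then $\xi\mapsto P(\xi,z[\xi])$ has degree at most $M$, and so
\begin{equation}\label{eq:extrap}
\cJ\big(\xi\mapsto P(\xi,z[\xi])\big)=\operatorname{Re}P(\ii,z).
\end{equation}

\section{Parabolic SPDEs driven by white and correlated noise}\label{sec:spde}

Here we state the assumptions and approximate the solution by a continuous function of finitely many noise increments. This approximation is only used to identify a limit.

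\subsection{Mild solutions}

Let $\cD\subset\R^d$, $d\ge1$, be a bounded convex polyhedron. Let $W$ be the Gaussian martingale measure with
\begin{equation}\label{eq:cov}
\E[W(\varphi)^2]=\int_0^T\Big(\int_{\cD^2}\varphi(s,x)\varphi(s,y)q(x,y)\dd x\dd y+\lambda^2\int_\cD\varphi(s,y)^2\dd y\Big)\dd s .
\end{equation}
We study the equation
\begin{equation}\label{eq:mild}
X(t,x)=v(t,x)+\int_0^t\!\!\int_\cD G(t-s,x,y)\big(f(X(s,y))\dd y\dd s+g(X(s,y))\,W(\mathrm ds,\mathrm dy)\big).
\end{equation}
It is the mild form of \eqref{eq:spde} when $G$ is the heat kernel and $v$ is the heat flow of the initial value. For a fixed $c_0>0$, let $\Gamma(t,x):=(4\pi c_0t)^{-d/2}e^{-|x|^2/(4c_0t)}$.

\begin{assumption}\label{ass}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The kernel $q$ is bounded, continuous and positive semidefinite. We have $\lambda\ge0$, and $\lambda=0$ if $d\ge2$.
\item The function $v$ is uniformly continuous on $[0,T]\times\cD$, and $G$ is uniformly continuous on $[\tau,T]\times\cD^2$ for every $\tau>0$. For some $\sigma\ge0$,
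\[
|G(t,x,y)|\le Ct^{-\sigma}\Gamma(t,x-y)\quad\text{and}\quad\theta:=2\sigma+\tfrac12\one_{\{\lambda>0\}}<1 .
\]
\item The functions $f,g\colon\R\to\R$ and $\Phi\colon\R^m\to\R$ have continuous bounded derivatives of orders $1,\dots,M+1$, and $\Phi$ is bounded.
\end{enumerate}
\end{assumption}

This assumption is in force from now on. Heat kernels have $\sigma=0$. We set
\begin{equation}\label{eq:gamma}
b:=\frac{1-\theta}2,\qquad \gamma:=6+\frac8b+\frac{3d(4b+1)}{b^2},
\end{equation}
and stress that $\gamma$ does not depend on $M$. We charge unit cost for an arithmetic operation, a comparison, an elementary function, a uniform or normal random number, and an evaluation of $G,v,q,f,g$ or $\Phi$. Remark~\ref{rem:approx} relaxes this for $G$.

We say that a kernel $H(t,x;s,y)$, defined for $s<t$, has \emph{modulus} $\phi$ if
\[
|H(t,x;s,y)|\le\phi(t-s)\,(t-s)^{-\sigma}\,\Gamma(t-s,x-y).
\]
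Note that $\int\Gamma(t,x)\dd x=1$ and that $\Gamma(t,x)\lesssim t^{-1/2}$ for $d=1$. For predictable $u,u'$, the It\^o isometry therefore gives
\begin{multline}\label{eq:ito}
\Big\|\int_0^t\!\!\int_\cD H(t,x;s,y)\big(u\dd y\dd s+u'\,W(\mathrm ds,\mathrm dy)\big)\Big\|_2^2\\
\lesssim\int_0^t\phi(t-s)^2(t-s)^{-\theta}\sup_y\big(\|u(s,y)\|_2+\|u'(s,y)\|_2\big)^2\dd s .
\end{multline}
Picard iteration as in \cite{W86} shows that \eqref{eq:mild} has a unique predictable solution with $\sup_{t,x}\|X(t,x)\|_2<\infty$.

\subsection{Piecewise constant kernels}

We call $(\tilde v,\tilde G)$ an \emph{$\varepsilon$-perturbation} if $|\tilde v-v|\le\varepsilon$, the kernel $\tilde G$ has modulus $C$, and $\tilde G-G$ has modulus $t\mapsto C\varepsilon t^{-b/2}$. By \emph{cells} we mean the products of the members of a finite partition of $[0,T]$ into intervals with those of a finite Borel partition of $\cD$.

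\begin{lemma}\label{lem:cells}
For $\varepsilon\in(0,1]$ there are cells and an $\varepsilon$-perturbation with the following properties. The function $\tilde v$ is constant on cells and $\tilde G$ is constant on pairs of cells. Moreover, $\tilde G(t,x;s,y)=0$ unless the time interval of $s$ strictly precedes that of $t$. The solution $\tilde X$ of \eqref{eq:mild} for $(\tilde v,\tilde G)$ satisfies $\sup_{t,x}\|X(t,x)-\tilde X(t,x)\|_2\lesssim\varepsilon$.
\end{lemma}

\begin{proof}
Let $\tau:=\varepsilon^{2/b}$ and use time intervals of length at most $\tau/4$. On each cell, let $\tilde v$ be one of the values of $v$. On each pair of cells on which $t-s\ge\tau/2$ throughout, let $\tilde G$ be one of the values of $G$. On these pairs $(t-s)^{-\sigma}\Gamma$ has a positive lower bound that does not depend on the partition. By uniform continuity, a fine enough partition gives $|\tilde G-G|\le\varepsilon(t-s)^{-\sigma}\Gamma$ there, and also $|\tilde v-v|\le\varepsilon$. On the other pairs put $\tilde G:=0$. There $t-s\le\tau$, so $1\le\varepsilon(t-s)^{-b/2}$. Hence $(\tilde v,\tilde G)$ is an $\varepsilon$-perturbation.

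Since $b+\theta=1-b$, \eqref{eq:ito} shows that $e(t):=\sup_x\|X(t,x)-\tilde X(t,x)\|_2^2$ satisfies
\[
e(t)\lesssim\varepsilon^2+\varepsilon^2\int_0^t(t-s)^{b-1}\dd s+\int_0^t(t-s)^{-\theta}e(s)\dd s .
\]
The singular Gronwall inequality gives the claim.
\end{proof}

\section{Pointwise sampling of noise on random meshes}\label{sec:scheme}

\subsection{Discretization setting}

A \emph{mesh} consists of times $T=t_0>t_1>\dots>t_N>0$ and finite sets of nodes $P_0,\dots,P_N\subset\cD$, where $P_0=\{x_1,\dots,x_m\}$. Note that the index runs backwards in time. The \emph{sites} of the mesh are the time indices $k$ and the pairs $(k,y)$ with $y\in P_k$, for $1\le k\le N$.

Let $Z_1,Z_2,\dots$ be independent, measurable, centered Gaussian fields with covariance $q$. Given a real \emph{amplitude} $a_i$ for each site $i$, we define for $j=N,\dots,0$ and $x\in P_j$
\begin{multline}\label{eq:scheme}
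U_j(x):=v(t_j,x)+\sum_{k>j}\sum_{y\in P_k}G(t_j-t_k,x,y)\\
\times\Big(a_k^2a_{k,y}^2\,f(U_k(y))+a_k\big(a_{k,y}^2Z_k(y)+\lambda a_{k,y}\big)\,g(U_k(y))\Big).
\end{multline}
One may think of $a_k^2$ as a time step and of $a_{k,y}^2$ as a cell volume. As in \cite{LP}, only nodal values of $Z_k$ occur. For real $a$ and complex $\alpha$ we put
\[
\Psi(a):=\Phi(U_0(x_1),\dots,U_0(x_m)),\qquad\hat\Psi(\alpha):=\cJ\big(\xi\mapsto\Psi(\alpha[\xi])\big).
\]
Then $|\hat\Psi|\le C$. A node with amplitude zero can be deleted without changing $\Psi$. So can a time with amplitude zero, together with its nodes.

For $\ell\ge0$ let $r:=2^{\ell+2}$ and $n:=r^2$. The \emph{random mesh of level $\ell$} and its weights $\omega_i$ are generated as follows.
\begin{enumerate}[label=(\roman*)]
\item The gaps $\tau_k=t_{k-1}-t_k$ are independent with $\IP(\tau_k>\tau)=e^{-n\tau^b/b}$, and $N$ is the last index with $t_N>0$. In reversed time, the $t_k$ form a counting process with intensity $\rho(s)=n(t_{k-1}-s)^{b-1}$ for $t_k\le s<t_{k-1}$. We set $\omega_k:=1/\rho(t_k)$.
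\item Given the times and $P_0,\dots,P_{k-1}$, the set $P_k$ is a Poisson process on $\cD$ with intensity
\[
\rho_k(y):=n\max\Big\{1,\ \max_{j<k}\max_{x\in P_j}\Gamma(t_j-t_k,x-y)\Big\}.
\]
We set $\omega_{k,y}:=1/\rho_k(y)$.
\end{enumerate}
These intensities ensure that $\omega_i\lesssim1/n$ and
\begin{equation}\label{eq:atoms}
\omega_k(t_j-t_k)^{b-1}\le\frac1n,\qquad\omega_{k,y}\,\Gamma(t_j-t_k,x-y)\le\frac1n,\qquad j<k,\ x\in P_j .
\end{equation}
To each site we attach a symmetric random sign $s_i$ and a copy $\eta_i$ of the variable in Lemma~\ref{lem:eta}. The signs, the $\eta_i$ and the fields $Z_k$ are independent of each other and of the mesh. The approximation of level $\ell$ is
\begin{equation}\label{eq:Ql}
Q_\ell:=\hat\Psi(\alpha),\qquad\alpha_i:=s_i\sqrt{\omega_i\eta_i}.
\end{equation}

We need two results on the random mesh. The first is proved in Appendix~\ref{sec:app}.

\begin{proposition}\label{prop:size}
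There is a random variable $Y$, at least $m$ plus the number of sites, such that the mesh of level $\ell$ is generated in $\cO(Y^2)$ operations and $\E[Y^3]\lesssim r^\gamma$.
\end{proposition}

The second replaces the partition of unity property of hat functions. We call nonnegative numbers $(A_i)$ \emph{$K$-balanced} if
\begin{equation}\label{eq:bal}
\sum_{k>j}A_k(t_j-t_k)^{b-1}\le K\quad\text{and}\quad\sum_{y\in P_k}A_{k,y}\,\Gamma(t_j-t_k,x-y)\le K,
\end{equation}
the first for all $j$ and the second for all $j<k$ and $x\in P_j$.

\begin{lemma}\label{lem:bal}
Let $K_0:=11+10T^b/b$. The numbers $\omega_i|\eta_i|^{3/2}$ are $K_0$-balanced outside an event of probability at most $Cr^\gamma e^{-\sqrt r}$.
\end{lemma}

\begin{proof}
By \eqref{eq:atoms}, every term in \eqref{eq:bal} is at most $r^{3/2}/n=r^{-1/2}$. For the first sum, condition on $t_0,\dots,t_j$. The weight cancels the intensity, so \eqref{eq:conc} applies with $\mu=5T^b/b$. For the second sum, condition on the times and on $P_0,\dots,P_{k-1}$. Then \eqref{eq:conc} applies with $\mu=5$. Thus each inequality fails with conditional probability at most $e^{-\sqrt r}$. In both cases the conditioning determines whether the inequality is among those required. A union bound gives the probability $\E[Y+Y^2]e^{-\sqrt r}$, and Proposition~\ref{prop:size} completes the proof.
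\end{proof}

\subsection{Stability and convergence}

In the next lemma the mesh is deterministic, and only the signs and the fields $Z_k$ are random. Let $\Theta:=[0,1]\times[-1,1]$, and let $\partial^\mu$ denote derivatives in $\vartheta\in\Theta$.

\begin{lemma}\label{lem:stab}
Let $(A_i)$ be $K$-balanced and $\delta\in(0,1]$. Let $a_i(\vartheta)=s_ic_i(\vartheta)$, where the $c_i\colon\Theta\to\R$ are deterministic and affine with $|\partial^\mu c_i|\le\delta^{|\mu|}A_i^{1/2}$ for $|\mu|\le1$. Then the following bounds hold uniformly in $\vartheta$, with constants that depend on the mesh and the amplitudes only through $K$.
\begin{enumerate}[label=(\roman*)]
\item $\|\partial^\mu\Psi(a(\vartheta))\|_2\lesssim\delta^{|\mu|}$ for $|\mu|\le M+1$.
\item $\|\Psi(a(\vartheta))-\tilde\Psi(a(\vartheta))\|_2\lesssim\varepsilon$ if $\tilde\Psi$ is computed with an $\varepsilon$-perturbation $(\tilde v,\tilde G)$.
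\end{enumerate}
\end{lemma}

\begin{proof}
Call an array $u=(u_k(y))$ adapted if $u_k(y)$ depends only on the signs and fields with time index greater than $k$. Put $|u|_p:=\max_{k,y}\|u_k(y)\|_p$. The array $U$ and its derivatives are adapted. They have finite moments because the recursion is finite.

Let $u,u'$ be adapted and let $H$ have modulus $\phi$. Denote by $\cK_H^\mu(u,u')_j(x)$ the double sum in \eqref{eq:scheme} with $H,u,u'$ in place of $G,f(U),g(U)$, and with $\partial^\mu$ applied to the three products $a_k^2a_{k,y}^2$, $a_ka_{k,y}^2$ and $a_ka_{k,y}$. These derivatives equal $1$, $s_k$ and $s_ks_{k,y}$ times deterministic numbers. By the Leibniz rule, these numbers are bounded by $C\delta^{|\mu|}$ times
\[
A_kA_{k,y},\qquad A_k^{1/2}A_{k,y}\qquad\text{and}\qquad(A_kA_{k,y})^{1/2},
\]
respectively. Fix $j$, $x\in P_j$ and $p\ge2$, and write $h_k:=t_j-t_k$ and $m_k:=\max_y(\|u_k(y)\|_p+\|u_k'(y)\|_p)$.

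By \eqref{eq:bal}, the drift part has $L^p$-norm at most $C\delta^{|\mu|}\sum_kA_k\phi(h_k)h_k^{-\sigma}m_k$. Note also that $\sum_kA_k\lesssim1$. The two noise parts are sums over $k$ of martingale differences, because of the factor $s_k$. The field $Z_k$ is independent of $u_k'$, and $\|Z_k(y)\|_p\lesssim q(y,y)^{1/2}\lesssim1$. By the triangle inequality in $y$ and \eqref{eq:bal}, the $k$th difference in the part containing $Z_k$ therefore has norm at most $C\delta^{|\mu|}A_k^{1/2}\phi(h_k)h_k^{-\sigma}m_k$. The part containing $\lambda$ is present only for $d=1$. For it we apply \eqref{eq:burk} to the signs $s_{k,y}$, which bounds the squared norm of the $k$th difference by
\[
C\delta^{2|\mu|}A_k\phi(h_k)^2h_k^{-2\sigma}m_k^2\sum_yA_{k,y}\Gamma(h_k,x-y)^2\lesssim\delta^{2|\mu|}A_k\phi(h_k)^2h_k^{-2\sigma-1/2}m_k^2 .
\]
Using the Cauchy--Schwarz inequality for the drift and \eqref{eq:burk} for the noise, we arrive at
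\begin{equation}\label{eq:key}
\|\cK_H^\mu(u,u')_j(x)\|_p^2\le C_p\,\delta^{2|\mu|}\sum_{k>j}A_k\,\phi(h_k)^2h_k^{-\theta}m_k^2 .
\end{equation}

Let $\phi$ be constant. Since $h^{-\theta}=h^bh^{b-1}$, \eqref{eq:bal} and \eqref{eq:key} give
\begin{equation}\label{eq:bounded}
|\cK_H^\mu(u,u')|_p\le C_p\,\delta^{|\mu|}(|u|_p+|u'|_p).
\end{equation}
Furthermore, $h^be^{-2\beta h}\le\beta^{-b}$ for $\beta>0$. In the equivalent norm $\max_{k,y}e^{-\beta t_k}\|u_k(y)\|_p$, the operator $\cK_H^0$ therefore has norm at most $C_p\beta^{-b/2}$. Taking $\beta$ large shows that, for adapted arrays with finite moments,
\begin{equation}\label{eq:gron}
u=w+\cK_H^0(u^1,u^2),\quad|u^1|+|u^2|\le C|u|\ \text{ pointwise}\quad\Longrightarrow\quad|u|_p\le C_p|w|_p .
\end{equation}

We claim that $|\partial^\mu U|_p\le C_p\delta^{|\mu|}$ for all $p\ge2$ and $|\mu|\le M+1$. For $\mu=0$, use \eqref{eq:gron} with $w=v+\cK_G^0(f(0),g(0))$. For $\mu\ne0$, differentiating \eqref{eq:scheme} gives
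\[
\partial^\mu U=w+\cK_G^0\big(f'(U)\partial^\mu U,\,g'(U)\partial^\mu U\big).
\]
Here $w$ is a finite linear combination of terms $\cK_G^{\mu-\nu}(f^{(e)}(U)\Pi,\,g^{(e)}(U)\Pi)$ with $\nu\le\mu$. The factor $\Pi$ is a product of $e$ derivatives of $U$, each of order less than $|\mu|$, with total order $|\nu|$. The case $e=0$ occurs only for $\nu=0$. By induction, H\"older's inequality and \eqref{eq:bounded}, we have $|w|_p\le C_p\delta^{|\mu|}$. Now \eqref{eq:gron} proves the claim, and (i) follows from the chain rule.

For (ii), write
\[
U-\tilde U=v-\tilde v+\cK^0_{G-\tilde G}(f(U),g(U))+\cK^0_{\tilde G}\big(f(U)-f(\tilde U),\,g(U)-g(\tilde U)\big).
\]
For the modulus of $G-\tilde G$ we have $\phi(h)^2h^{-\theta}\lesssim\varepsilon^2h^{b-1}$. Hence \eqref{eq:key}, \eqref{eq:bal} and \eqref{eq:gron} give $|U-\tilde U|_2\lesssim\varepsilon$.
\end{proof}

The lemma applies to \eqref{eq:Ql}. Indeed, $\sqrt{\eta_i}$ is real unless $|\eta_i|=r$, so $c_i(\xi):=(\sqrt{\omega_i\eta_i})[\xi]$ satisfies
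\begin{equation}\label{eq:env}
|c_i|^2\le2\omega_i|\eta_i|^{3/2},\qquad|\partial_\xi c_i|^2\le r^{-1/2}\omega_i|\eta_i|^{3/2}.
\end{equation}

\begin{proposition}\label{prop:conv}
As $\ell\to\infty$, $\E[Q_\ell]\to Q$.
\end{proposition}

\begin{proof}
Fix $\xi\in[0,1]$ and let $a:=\alpha[\xi]$. The coefficients of $\cJ$ sum to $1$, so it suffices to show that $\E[\Psi(a)]\to Q$. Given the mesh, the $a_i$ are independent and symmetric. They satisfy $a_i^2\le2r\omega_i\lesssim1/r$, and $a_i^2$ has conditional mean $\kappa\omega_i$ for a constant $\kappa$ with $|\kappa-1|\le16/r$.

We first show that the noise converges. For a bounded Borel function $\varphi$, let
\[
V_k:=\sum_{y\in P_k}\varphi(t_k,y)a_{k,y}^2,\qquad V_k':=\sum_{y\in P_k}\varphi(t_k,y)\big(a_{k,y}^2Z_k(y)+\lambda a_{k,y}\big),
\]
and put $\Lambda_\ell(\varphi):=\sum_ka_k^2V_k$ and $W_\ell(\varphi):=\sum_ka_kV_k'$. We work in reversed time and regard the nodes, the amplitudes and the field with index $k$ as the mark of $t_k$.

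Given the past, $t_k=s$ and $Z_k$, both $V_k$ and $V_k'$ are Poisson sums. The mean of $V_k'$ is $\kappa\int\varphi Z_k\dd y$ and its variance is $\kappa\lambda^2\int\varphi^2\dd y+\cO(1/r)\int Z_k^2\dd y$. For $j\le4$ its $j$th cumulant is bounded by $C\int(1+|Z_k|)^j\dd y$. Treating $V_k$ in the same way and averaging over $Z_k$, we obtain
\begin{gather*}
\E_s[V_k]=\kappa\int_\cD\varphi(s,y)\dd y,\qquad\E_s[V_k^2+(V_k')^4]\lesssim1,\\
\E_s[(V_k')^2]=\kappa^2\int_{\cD^2}\varphi(s,x)\varphi(s,y)q(x,y)\dd x\dd y+\kappa\lambda^2\int_\cD\varphi(s,y)^2\dd y+\cO(1/r),
\end{gather*}
with deterministic constants.

The partial sums of $W_\ell(\varphi)$ form a martingale in reversed time. Since $\omega_k=1/\rho(t_k)$, its predictable variation over $[t,T]$ is $\kappa\int_t^T\E_s[(V')^2]\dd s$. This tends to the variance of $W(\varphi\one_{[t,T]})$. By \eqref{eq:comp}, $\E\sum_k(a_kV_k')^4\lesssim1/r$. The central limit theorem thus gives $W_\ell(\varphi)\to W(\varphi)$ in law. Similarly, $\Lambda_\ell(\varphi)$ has compensator $\kappa^2\iint\varphi$ and variance $\E\sum_ka_k^4V_k^2\lesssim1/r$.

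Now fix $\varepsilon$ and take the cells $B$ and the perturbation from Lemma~\ref{lem:cells}. By linearity in $\varphi$, the vector $(\Lambda_\ell(\one_B),W_\ell(\one_B))_B$ converges in law to $(|B|,W(\one_B))_B$. Consider the explicit recursion
\[
u_B=\tilde v_B+\sum_{B'}\tilde G_{B,B'}\big(f(u_{B'})\,l_{B'}+g(u_{B'})\,w_{B'}\big),
\]
whose solution depends continuously on $(l_B,w_B)_B$. For the first vector it yields the values of $\tilde U$, and for the second those of $\tilde X$. Therefore
\[
\E[\tilde\Psi(a)]\to\E[\Phi(\tilde X(T,x_1),\dots,\tilde X(T,x_m))].
\]
By Lemma~\ref{lem:cells}, the limit differs from $Q$ by $\cO(\varepsilon)$.

Finally, condition on the mesh and the $\eta_i$. Lemmas~\ref{lem:bal} and~\ref{lem:stab}(ii), \eqref{eq:env} and the boundedness of $\Phi$ give $\E|\Psi(a)-\tilde\Psi(a)|\lesssim\varepsilon+r^\gamma e^{-\sqrt r}$. Let $\ell\to\infty$ and then $\varepsilon\to0$.
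\end{proof}

\subsection{The main result}

We now couple the levels $\ell\ge1$ and $\ell-1$. Quantities of level $\ell-1$ carry a prime, so $r'=r/2$ and $n'=n/4$. Generate everything of level $\ell$. Number the sites $i=1,\dots,I$ in the following order: the time $t_1$, the nodes of $P_1$, the time $t_2$, the nodes of $P_2$, and so on.

We go through the sites in this order and thin them. The time $t_0$ and the set $P_0$ always count as kept. At site $i$, let $1/\omega_i'$ be the intensity of level $\ell-1$, computed from the times kept so far and their kept nodes. These form a subset of the fine mesh and $n'<n$, so $\omega_i'\ge\omega_i$. Using a new uniform random number, set $B_i:=1$ and keep the site with probability $\omega_i/\omega_i'$. Otherwise set $B_i:=0$. With new independent variables $\eta_i'$ from Lemma~\ref{lem:eta} for $r'$, put
\[
\alpha_i':=B_is_i\sqrt{\omega_i'\eta_i'} .
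\]
Let $\nu_i$ and $\nu_i'$ be the laws of $\alpha_i$ and $\alpha_i'$ given the mesh and $B_1,\dots,B_{i-1}$. They are explicit and have at most $4M+5$ atoms. By symmetry and Lemma~\ref{lem:eta},
\begin{equation}\label{eq:match}
\int z^j\,\nu_i(\mathrm dz)=\int z^j\,\nu_i'(\mathrm dz)=\omega_i\one_{\{j=2\}},\qquad1\le j\le M .
\end{equation}
The corrections are $D_0:=Q_0$ and, for $\ell\ge1$,
\begin{equation}\label{eq:D}
D_\ell:=\sum_{i=1}^I\int F_i(z)\,(\nu_i-\nu_i')(\mathrm dz),\qquad F_i(z):=\hat\Psi(\alpha_1',\dots,\alpha_{i-1}',z,\alpha_{i+1},\dots,\alpha_I).
\end{equation}
The integrals are finite sums and are computed exactly. No derivative of $f$, $g$ or $\Phi$ is evaluated.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold with $M\ge4\gamma$, where $\gamma$ is given by \eqref{eq:gamma}.
\begin{enumerate}[label=(\roman*)]
\item The expected costs of $Q_\ell$ and $D_\ell$ are $\cO(2^{\gamma\ell})$. We have $\E[D_\ell]=\E[Q_\ell]-\E[Q_{\ell-1}]$ for $\ell\ge1$, and
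\[
\|D_\ell\|_2+|\E[Q_\ell]-Q|\lesssim2^{-\ell M/6},\qquad\ell\ge0 .
\]
\item Let $L\ge0$ be an independent random level with $\IP(L=\ell)=p_\ell$ proportional to $2^{-(\gamma+1)\ell}$. Then $\hat Q:=D_L/p_L$ satisfies \eqref{eq:goal}. In particular, $Q$ can be computed with root mean square error $\varepsilon\in(0,1]$ at expected cost $\cO(\varepsilon^{-2})$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Cost.} The nodal values of the fields $Z_k$ are obtained from pivoted Cholesky factorizations in $\cO(Y^3)$ operations. The thinning takes $\cO(Y^2)$ operations, as does one evaluation of $\Psi$. Formula \eqref{eq:D} needs $\cO(Y)$ such evaluations. Proposition~\ref{prop:size} gives the bound on the cost.

\emph{Mean.} By Section~\ref{sec:pp}, the kept times have the law of the times of level $\ell-1$. Condition on all times and on which of them are kept. For a kept time $t_k$, condition also on $P_0,\dots,P_{k-1}$ and their thinning. The kept nodes of $P_k$ then form a Poisson process with the intensity of level $\ell-1$. Hence the kept times and their kept nodes form a random mesh of level $\ell-1$, with weights $\omega_i'$. All other sites can be deleted when $\hat\Psi(\alpha')$ is evaluated. So $\hat\Psi(\alpha')$ has the law of $Q_{\ell-1}$.

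Since $F_i(\alpha_i')=F_{i+1}(\alpha_{i+1})$, we have
\[
\hat\Psi(\alpha)-\hat\Psi(\alpha')=\sum_{i=1}^I\big(F_i(\alpha_i)-F_i(\alpha_i')\big).
\]
In the $i$th term, condition on the mesh, the fields, $(B_j,s_j,\eta_j')_{j<i}$ and $(s_j,\eta_j)_{j>i}$. This fixes the function $F_i$, while $\alpha_i$ and $\alpha_i'$ have the laws $\nu_i$ and $\nu_i'$. As $|F_i|\le C$ and $\E[I]<\infty$, we conclude that $\E[D_\ell]=\E[Q_\ell]-\E[Q_{\ell-1}]$.

\emph{Second moment.} Let $\ell\ge1$, and let $\mathcal G$ be the $\sigma$-algebra generated by the mesh and all $\eta_i,\eta_i',B_i$. Let $E\in\mathcal G$ be the event that $(\omega_i|\eta_i|^{3/2})$ is $K_0$-balanced on the fine mesh and $(\omega_i'|\eta_i'|^{3/2})$ is $K_0$-balanced on the kept mesh. We claim that on $E$, for every $i$,
\begin{equation}\label{eq:claim}
\E\Big[\Big(\int F_i\dd(\nu_i-\nu_i')\Big)^2\,\Big|\,\mathcal G\Big]\lesssim r^{-(M+1)/2}.
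\end{equation}
If $i$ is a node of a discarded time, then $F_i$ is constant and the integral vanishes. Otherwise, delete the discarded sites among $1,\dots,i-1$, together with the nodes of the deleted times. This does not change $F_i$. Put $R:=(2r\omega_i')^{1/2}$. For $\vartheta=(\xi,\upsilon)\in\Theta$, define on the remaining sites
\[
(c_j(\vartheta),A_j):=\begin{cases}
\big((\sqrt{\omega_j'\eta_j'})[\xi],\ 2\omega_j'|\eta_j'|^{3/2}\big),&j<i,\\[2pt]
\big(R\upsilon,\ 2r^{3/2}\omega_i'\big),&j=i,\\[2pt]
\big((\sqrt{\omega_j\eta_j})[\xi],\ 2\omega_j|\eta_j|^{3/2}\big),&j>i.
\end{cases}
\]
By \eqref{eq:env} on both levels, $|\partial^\mu c_j|\le\delta^{|\mu|}A_j^{1/2}$ with $\delta:=r^{-1/4}$.

We check that $(A_j)$ is balanced. In any of the sums \eqref{eq:bal}, the sites after $i$ contribute at most $2K_0$, by the bound on the fine mesh. Suppose that the sum contains a site numbered at most $i$. Then the time or node from which the sum is taken comes before that site in our order, or has index $0$. Since it was not deleted, it belongs to the kept mesh. Hence the sites before $i$ contribute at most $2K_0$. By \eqref{eq:atoms} for $\omega_i'$, site $i$ contributes at most $2r^{3/2}/n'\le4$. Thus $(A_j)$ is $(4K_0+4)$-balanced.

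Let $\psi(\vartheta)$ be the value of $\Psi$ for the amplitudes $s_jc_j(\vartheta)$, with $s_i$ replaced by $1$. Conditioning on $s_i=1$ at most doubles a second moment. Lemma~\ref{lem:stab}(i) therefore bounds the conditional $L^2$-norm of $\partial^\mu\psi(\vartheta)$ by $C\delta^{|\mu|}$. Let $P$ be the Taylor polynomial of $\psi$ at $0$ of degree $M$. By the integral form of the remainder, $\psi(\vartheta)-P(\vartheta)$ has conditional $L^2$-norm $\cO(\delta^{M+1})$ for every $\vartheta\in\Theta$.

Every atom $z$ of $\nu_i$ or $\nu_i'$ satisfies $|z[\xi]|\le R$, and
\[
F_i(z)=\cJ\big(\xi\mapsto\psi(\xi,z[\xi]/R)\big).
\]
The integral in \eqref{eq:claim} is thus a linear combination of boundedly many values of $\psi$. The points and coefficients are $\mathcal G$-measurable, and the coefficients are bounded. If $\psi$ is replaced by $P$, then by \eqref{eq:extrap} and \eqref{eq:match} the combination becomes
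\[
\operatorname{Re}\int P(\ii,z/R)\,(\nu_i-\nu_i')(\mathrm dz)=0 .
\]
This proves \eqref{eq:claim}.

Outside $E$ we use $|D_\ell|\lesssim Y$. H\"older's inequality, Proposition~\ref{prop:size} and Lemma~\ref{lem:bal} on both levels give
\[
\E[D_\ell^2]\lesssim\E[Y^3]^{2/3}\big(r^{-(M+1)/2}+\IP(E^c)^{1/3}\big)\lesssim r^{2\gamma/3-(M+1)/2}\le r^{-M/3}.
\]

\emph{Conclusion.} By Proposition~\ref{prop:conv}, $Q-\E[Q_\ell]=\sum_{j>\ell}\E[D_j]$, which completes (i). Since $\sum_\ell\E|D_\ell|<\infty$, we also get $\E[\hat Q]=\sum_\ell\E[D_\ell]=Q$. As $M/3\ge4\gamma/3\ge\gamma+2$, the series
\[
\E[\hat Q^2]=\sum_\ell\frac{\E[D_\ell^2]}{p_\ell}\qquad\text{and}\qquad\sum_\ell p_\ell2^{\gamma\ell}
\]
converge. The second bounds the expected cost up to a constant. An average of $\lceil\operatorname{Var}(\hat Q)\varepsilon^{-2}\rceil+1$ independent copies of $\hat Q$ has the stated error and cost.
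\end{proof}

\begin{remark}
Suppose that Assumption~\ref{ass}(c) holds for every $M$. Since $\gamma$ does not depend on $M$, part (i) gives for every $\beta>0$ a scheme with expected cost $\mathcal N$ and weak error $\cO(\mathcal N^{-\beta})$.
\end{remark}

\begin{remark}\label{rem:approx}
Exact values of $G$ are not needed. It suffices to have kernels $G_\ell$, computable in $\cO((\ell+1)^C)$ operations, such that $G_\ell-G$ has modulus $C2^{-\ell M}$. Compute $D_0$ with $G_0$. For $\ell\ge1$, compute \eqref{eq:D} with $G_{\ell-1}$ and add the difference between the values of $Q_\ell$ for $G_\ell$ and $G_{\ell-1}$, using the same random input. The means still telescope. By Lemmas~\ref{lem:bal} and~\ref{lem:stab}(ii), the added term has $L^2$-norm $\cO(2^{-\ell M})$ and the limit is still $Q$. The estimate of \eqref{eq:D} used only the modulus of the kernel, so \eqref{eq:goal} remains true.
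\end{remark}

\section{Example equations}\label{sec:examples}

We verify Assumption~\ref{ass}(a)--(b) in three cases. In each of them, Theorem~\ref{thm:main} applies to all $f,g,\Phi$ that satisfy part (c) with $M\ge4\gamma$. No lower bound on $|g|$ is required.

\begin{example}[Space-time white noise]\label{ex:white}
Let $\cD=(0,1)$, $q=0$, $\lambda=1$ and $c_0=1$. The Dirichlet and Neumann heat kernels are
\[
G(t,x,y)=\sum_{k\in\mathbb Z}\big(\Gamma(t,x-y+2k)\mp\Gamma(t,x+y+2k)\big).
\]
Every spatial argument has absolute value at least $|x-y|$, and at least $|k|+1$ if $|k|\ge3$. In the latter case both terms are at most $e^{-k^2/(4T)}\Gamma(t,x-y)$. Hence (b) holds with $\sigma=0$, and the truncation to $|k|\le\ell+2$ satisfies the hypotheses of Remark~\ref{rem:approx}. If the initial value is a finite sum of eigenfunctions, then $v$ is elementary too. The theorem covers $g(u)=u$, the coefficient in the lower bound of \cite{DG01}, as well as nonlinear $g$. Here $b=1/4$ and $\gamma=134$. We have not tried to reduce this exponent.
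\end{example}

\begin{example}[Bounded covariance kernels]
Let $\cD=(0,1)^d$ and $\lambda=0$. The heat kernel is a product of the kernels in Example~\ref{ex:white}, so $b=1/2$ and $\gamma=22+36d$. Any bounded continuous $q$ is allowed. This includes the Mat\'ern kernels of every smoothness, and the Gaussian, compactly supported and factorizable kernels of \cite[Section~5]{LP}. Neither the roughness of $q$ nor the dimension affects the exponent in the cost $\cO(\varepsilon^{-2})$. For a general polyhedron the theorem requires access to the Green's function, which finite element methods avoid. We have not removed this requirement.
\end{example}

\begin{example}[Stochastic Volterra equations]
Let $\mathsf H\in(0,1/2]$, $\cD=(0,1)$, $q=1$, $\lambda=0$ and $v=x_0\in\R$. Let $G$ be $t^{\mathsf H-1/2}$ times the Neumann kernel, which has integral $1$ in $y$. By uniqueness, the solution of \eqref{eq:mild} does not depend on $x$ and solves
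\[
X(t)=x_0+\int_0^t(t-s)^{\mathsf H-1/2}\big(f(X(s))\dd s+g(X(s))\dd B(s)\big)
\]
for a Brownian motion $B$. Here $\sigma=1/2-\mathsf H$ and $b=\mathsf H$. Thus $\E[\Phi(X(T))]$ can be computed at cost $\cO(\varepsilon^{-2})$ however small $\mathsf H$ is.
\end{example}

\begin{thebibliography}{99}

\bibitem{AB21} {\sc A.~Alfonsi and V.~Bally}, {\em A generic construction for high order approximation schemes of semigroups using random grids}, Numer. Math., 148 (2021), pp.~743--793.

\bibitem{AK17} {\sc P.~Andersson and A.~Kohatsu-Higa}, {\em Unbiased simulation of stochastic differential equations using parametrix expansions}, Bernoulli, 23 (2017), pp.~2028--2057.

\bibitem{AGK26} {\sc L.~Anzeletti, M.~Gerencs\'er, and H.~Kremp}, {\em Overcoming the spatial order barrier for nonlinear SPDEs with additive space-time white noise}, arXiv:2608.28727, 2026.

\bibitem{BK15} {\sc V.~Bally and A.~Kohatsu-Higa}, {\em A probabilistic interpretation of the parametrix method}, Ann. Appl. Probab., 25 (2015), pp.~3095--3138.

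\bibitem{BLS13} {\sc A.~Barth, A.~Lang, and C.~Schwab}, {\em Multilevel Monte Carlo method for parabolic stochastic partial differential equations}, BIT, 53 (2013), pp.~3--27.

\bibitem{BM15} {\sc S.~Bonaccorsi and S.~Mazzucchi}, {\em High order heat-type equations and random walks on the complex plane}, Stochastic Process. Appl., 125 (2015), pp.~797--818.

\bibitem{BD18} {\sc C.-E.~Br\'ehier and A.~Debussche}, {\em Kolmogorov equations and weak order analysis for SPDEs with nonlinear diffusion coefficient}, J. Math. Pures Appl., 119 (2018), pp.~193--254.

\bibitem{B81} {\sc P.~Br\'emaud}, {\em Point processes and queues: martingale dynamics}, Springer, New York, 1981.

\bibitem{CHJZ22} {\sc N.~K.~Chada, H.~Hoel, A.~Jasra, and G.~E.~Zouraris}, {\em Improved efficiency of multilevel Monte Carlo for stochastic PDE through strong pairwise coupling}, J. Sci. Comput., 93 (2022).

\bibitem{CJK19} {\sc D.~Conus, A.~Jentzen, and R.~Kurniawan}, {\em Weak convergence rates of spectral Galerkin approximations for SPDEs with nonlinear diffusion coefficients}, Ann. Appl. Probab., 29 (2019), pp.~653--716.

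\bibitem{DG01} {\sc A.~M.~Davie and J.~G.~Gaines}, {\em Convergence of numerical schemes for the solution of parabolic stochastic partial differential equations}, Math. Comp., 70 (2001), pp.~121--134.

\bibitem{D11} {\sc A.~Debussche}, {\em Weak approximation of stochastic partial differential equations: the nonlinear case}, Math. Comp., 80 (2011), pp.~89--117.

\bibitem{EK86} {\sc S.~N.~Ethier and T.~G.~Kurtz}, {\em Markov processes: characterization and convergence}, Wiley, New York, 1986.

\bibitem{G15} {\sc M.~B.~Giles}, {\em Multilevel Monte Carlo methods}, Acta Numer., 24 (2015), pp.~259--328.

\bibitem{Gy99} {\sc I.~Gy\"ongy}, {\em Lattice approximations for stochastic quasi-linear parabolic partial differential equations driven by space-time white noise II}, Potential Anal., 11 (1999), pp.~1--37.

\bibitem{HHP25} {\sc A.-L.~Haji-Ali, H.~Hoel, and A.~Petersson}, {\em The multi-index Monte Carlo method for semilinear stochastic partial differential equations}, preprint, 2025.

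\bibitem{HS23} {\sc A.-L.~Haji-Ali and A.~Stein}, {\em An antithetic multilevel Monte Carlo-Milstein scheme for stochastic partial differential equations}, preprint, 2023.

\bibitem{HTT17} {\sc P.~Henry-Labord\`ere, X.~Tan, and N.~Touzi}, {\em Unbiased simulation of stochastic differential equations}, Ann. Appl. Probab., 27 (2017), pp.~3305--3341.

\bibitem{J75} {\sc J.~Jacod}, {\em Multivariate point processes: predictable projection, Radon--Nikodym derivatives, representation of martingales}, Z. Wahrsch. Verw. Gebiete, 31 (1975), pp.~235--253.

\bibitem{J53} {\sc A.~Jensen}, {\em Markoff chains as an aid in the study of Markoff processes}, Skand. Aktuarietidskr., 36 (1953), pp.~87--91.

\bibitem{LaP17} {\sc G.~Last and M.~Penrose}, {\em Lectures on the Poisson process}, Cambridge University Press, 2017.

\bibitem{LP} {\sc G.~Lord and A.~Petersson}, {\em Piecewise linear interpolation of noise in finite element approximations of parabolic SPDEs}, arXiv:2210.11102, 2022.

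\bibitem{M11} {\sc D.~McLeish}, {\em A general method for debiasing a Monte Carlo estimator}, Monte Carlo Methods Appl., 17 (2011), pp.~301--315.

\bibitem{PV26} {\sc S.~Portaro and C.~V\'azquez}, {\em Numerical methods for Langevin-type SPDE: an implicit Milstein approach and multilevel Monte Carlo techniques}, arXiv:2607.19188, 2026.

\bibitem{RG15} {\sc C.-H.~Rhee and P.~W.~Glynn}, {\em Unbiased estimation with square root convergence for SDE models}, Oper. Res., 63 (2015), pp.~1026--1043.

\bibitem{W86} {\sc J.~B.~Walsh}, {\em An introduction to stochastic partial differential equations}, in Lecture Notes in Math. 1180, Springer, Berlin, 1986, pp.~265--439.

\end{thebibliography}

\appendix

\section{A moment bound for the size of the random mesh}\label{sec:app}

A very short gap can multiply the number of nodes by a factor of order $n$. We show that such gaps are rare enough for the size to stay polynomial in $n$.

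\begin{proof}[Proof of Proposition~\ref{prop:size}]
We generate $P_k$ by thinning a Poisson process of proposals. Two intensities dominate $\rho_k$ and can be sampled directly. One is the constant $n\max\{1,\Gamma(\tau_k,0)\}$ on $\cD$. The other is
\[
n\Big(\one_\cD(y)+\sum_{j<k}\sum_{x\in P_j}\Gamma(t_j-t_k,x-y)\Big),\qquad y\in\R^d .
\]
We use the one with the smaller total mass and denote the number of proposals by $\Pi_k$. Let $Y_0:=m$, $Y_k:=Y_{k-1}+1+\Pi_k$ and $Y:=Y_N$. Each proposal is drawn and tested in $\cO(Y)$ operations, so the total cost is $\cO(Y^2)$.

Given the times and the previous proposals, $\Pi_k$ is Poisson with mean at most
\[
Cn\min\{\tau_k^{-d/2},Y_{k-1}\}.
\]
A Poisson variable with mean $\mu$ has third moment at most $(1+\mu)^3$. Let $y_k$ be the $L^3$-norm of $Y_k$ given the times, and fix $\tau_*\in(0,1]$. By Minkowski's inequality,
\[
y_k\le y_{k-1}+Cn\tau_*^{-d/2}\ \text{ if }\tau_k\ge\tau_*,\qquad y_k\le C_1n\,y_{k-1}\ \text{ if }\tau_k<\tau_*,
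\]
with $C_1\ge1$. Hence $y_N\lesssim(N+1)n\tau_*^{-d/2}(C_1n)^J$, where $J$ is the number of $k\le N$ with $\tau_k<\tau_*$.

The gaps are independent, and $\one_{\{N=k\}}\le e^{T-\tau_1-\dots-\tau_k}$. Therefore
\[
\E\big[(N+1)^3(C_1n)^{3J}\big]\le e^T\sum_{k\ge0}(k+1)^3\varkappa^k,\qquad\varkappa:=\E[e^{-\tau_1}]+(C_1n)^3\,\IP(\tau_1<\tau_*).
\]
Since $\IP(\tau_1>n^{-1/b})=e^{-1/b}$, we have $\E[e^{-\tau_1}]\le1-2cn^{-1/b}$ with $c:=e^{-1/b}/4$. Also, $\IP(\tau_1<\tau_*)\le n\tau_*^b/b$. Choose $\tau_*:=c'n^{-(4b+1)/b^2}$ with $c'>0$ so small that $\varkappa\le1-cn^{-1/b}$. The series is then $\cO(n^{4/b})$, and
\[
\E[Y^3]\lesssim n^{3+4/b}\,\tau_*^{-3d/2}\lesssim n^{\gamma/2}=r^\gamma .\qedhere
\]
\end{proof}

\end{document}
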